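# Reflective algebraic billiards, confocal conics and branching trajectories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify, for every $k$, the complex algebraic planar billiards with an open set of $k$-periodic orbits. All of them are built from flat mirrors, reflections that cancel, and commuting reflections in confocal conics. In particular, $k$ is even. For algebraic mirrors, this solves a problem and proves a conjecture of A. Glutsyuk.

## 1. Reflective billiards.

Let $C_1,C_2$ be confocal ellipses. It is classical that the reflections in these curves commute [13]. Hence there is a two-parameter family of closed quadrilaterals which reflect in $C_1,C_2,C_1,C_2$. This paper concerns the description of all such families, with any number of algebraic mirrors.

Let us recall the definitions. Extend the Euclidean scalar product bilinearly to $\mathbb C^2\subset\mathbb{CP}^2$. A line is *isotropic* if it passes through one of the isotropic points $(1:\pm i:0)$. In the dual plane, the isotropic lines form a pair of lines $Q=0$, where $Q$ is a quadratic form.

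A *mirror* is an irreducible algebraic curve other than an isotropic line. The *reflection* at a generic point $x$ of a mirror is the involution of the pencil of lines through $x$ which fixes the tangent and interchanges the two isotropic lines. Smooth conics are *confocal* if their dual conics lie in one pencil with $Q$.

A sequence of mirrors $\Gamma_1,\dots,\Gamma_k$ is a *$k$-reflective billiard* if it has a two-parameter family of closed polygons $x_1\dots x_k$, $x_i\in\Gamma_i$, which obey the reflection law, have distinct neighboring vertices, and have edges transversal to the mirrors.

This notion was introduced by A. Glutsyuk [3] as a common complexification of V. Ivrii's conjecture on periodic trajectories [9] and A. Plakhov's conjecture on invisibility [12]. In [3], [4] he posed the problem of classifying the $k$-reflective algebraic and analytic billiards, and he conjectured in [4] that none exist for odd $k$. He settled the cases $k=3$ in [4] and $k=4$ in [3], [5]. He also excluded odd $k$ for algebraic mirrors which avoid the isotropic points [4]. M. Weinreich [15] showed that the billiard in a single generic curve of a given degree is not $k$-reflective for any $k$. For projective reflection laws the situation is different, and odd periods occur [8].

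We solve the problem and prove the conjecture for all $k$ and all algebraic mirrors (Theorem 2.1). The mirrors may be singular and may pass through the isotropic points. Non-algebraic mirrors are not treated here.

Our setting resembles the way E. Lakshtanov and B. Vainberg [10], following D. Vassiliev and Yu. Safarov [14], treat periodic rays of a transmission problem. They let a ray split whenever it can, regard a billiard trajectory as one path in the resulting tree, and continue segments along the whole lines containing them. In their problem the splitting comes from two Hamiltonians. Here a whole line splits at all of its intersections with the next mirror. We show that, once the obvious relations are removed, the paths of this tree are Galois conjugate. If one path closed up, all of them would, and this is impossible. Controlling a tower of Galois groups by discriminants is a method familiar from R. Odoni's work on iterated polynomials [11].

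We need the following theorem of M. Bialy, A. Mironov and A. Glutsyuk, see [2] and [6, Section 1.2], where it is stated for the dual curve.

**Theorem 1.1.** *Let $\Gamma$ be a mirror other than a line. Suppose that a non-constant rational function on the dual plane has poles only on $Q=0$ and is preserved by the reflections at the points of $\Gamma$. Then $\Gamma$ is a conic.*

## 2. Classification and branching trajectories.

Let $\ell_0$ be a generic line, and let $L_0=\mathbb C(\ell_0)$ be the field of rational functions of $\ell_0$. A *trajectory* is a sequence $\ell_0,x_1,\ell_1,\dots,x_k,\ell_k$, defined over the algebraic closure of $L_0$, where $x_i\in\ell_{i-1}\cap\Gamma_i$ and $\ell_i$ is the reflection of $\ell_{i-1}$ at $x_i$. Every $\ell_i$ is again generic. The trajectory is *closed* if $\ell_k=\ell_0$. A billiard is $k$-reflective exactly when it has a closed trajectory with distinct neighboring vertices.

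Consider three moves. None of them changes $\ell_0$ or $\ell_k$.

**I.** Delete a *return*, that is, two consecutive reflections at the same point of the same mirror.

**II.** Let $H$ be a flat mirror and $g$ the symmetry in $H$. Replace consecutive reflections in $H,\Gamma$ by the corresponding reflections in $g\Gamma,H$.

**III.** Interchange two consecutive reflections in confocal conics (see Section 4).

**Theorem 2.1.** *Let $\Gamma_1,\dots,\Gamma_k$ be arbitrary mirrors. Then*

*1) The last line of a trajectory is a rational function of the first one if and only if moves I–III transform it into a trajectory, possibly empty, with only flat mirrors.*

*2) The trajectory is closed if and only if, in addition, the product of the symmetries in these flat mirrors is the identity.*

*3) There are no $k$-reflective billiards with odd $k$.*

**Remark.** Thus all reflective billiards arise from relations between symmetries of the plane by applying the moves backwards. For $k=4$ one obtains the three types of [3]: four lines, the sequences $H,\Gamma,H,g\Gamma$, and two confocal conics.

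A *block* is either one reflection in a mirror of degree at least three, or a *conic block*. The latter consists of $n_1\ge1$ reflections in $C_1$, then $n_2\ge1$ reflections in $C_2$, and so on, where $C_1,\dots,C_r$ are distinct confocal conics. A trajectory is *reduced* if it has no flat mirrors and no returns, and each maximal string of reflections in confocal conics is a conic block.

**Theorem 2.2.** *Consider a reduced trajectory with $k\ge1$. Then*

*1) Every trajectory without returns which has the same first line and the same sequence of mirrors is conjugate to it over $L_0$.*

*2) The line $\ell_k$ is not a rational function of $\ell_0$.*

Theorem 2.2 is proved in Sections 3–5.

**Proof of Theorem 2.1.** Use move II to bring all flat mirrors to the end. Shorten the curved part as much as possible by moves I and III, and then sort each confocal string by move III. The curved part is now reduced. If $\ell_k$ is rational in $\ell_0$, this part is empty by Theorem 2.2. The converse is clear.

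Statement 2) follows, since an isometry fixing a generic line is the identity. Finally, the moves preserve the parity of $k$, and a product of an odd number of symmetries has determinant $-1$. ∎

Below, all elements considered modulo squares are nonzero. The *support* $\operatorname{supp}\Delta$ of a rational function $\Delta$ on the dual plane is the set of irreducible curves, other than the two components of $Q=0$, along which $\Delta$ has odd order.

## 3. Mirrors of degree three and higher.

Let $\Gamma$ have degree $n\ge3$. Let a generic line $\ell$ reflect at $x\in\Gamma$ to $\ell'$. Put $L=\mathbb C(\ell)$, $L'=\mathbb C(\ell')$ and $K=L(x)=L'(x)$.

The field $U$ generated by all points of $\ell\cap\Gamma$ has Galois group $S_n$ over $L$ [1, Chapter III, §1]. Its only quadratic subfield is $L(\sqrt D)$, where $D$ is the *discriminant*. The support of $D$ consists of the dual curve $\Gamma^*$, which has degree at least three, and possibly of pencils through singular points of $\Gamma$. For a function $\Delta$ of a line and $y\in\ell\cap\Gamma$, denote by $\Delta_y$ its value on the line reflected at $y$.

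The field $K$ is the function field of the surface of pairs $(x,\ell)$. A *family* is an irreducible curve $e$ on this surface along which $x$ is not constant, and whose generic line is neither isotropic nor tangent to $\Gamma$ at $x$. The reflection acts on the families as an involution.

Let $\pi(e)$ and $\pi'(e)$ be the curves traced by $\ell$ and $\ell'$. Both $K/L$ and $K/L'$ are unramified at $e$. Since $n\ge3$, every irreducible curve not contained in $Q=0$ equals $\pi(e)$ for some family $e$.

The next lemma is close to the results on complex caustics in [7].

**Lemma 3.1.** *Let $S$ be a finite set of families. Suppose that the condition $e\in S$ depends only on $\pi(e)$, and also that it depends only on $\pi'(e)$. Then $S$ is empty.*

**Proof.** Suppose not, and let $P=0$ be the reduced equation of the union of all curves $\pi(e),\pi'(e)$, $e\in S$. The set of families lying over $P=0$ is invariant under the reflection.

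On the pencil through a generic point of $\Gamma$, the zeros of $P$ other than the tangent are simple and come from these families. Hence the divisor of $G=P^2/Q^{\deg P}$ on this pencil is invariant. The reflection is an involution, so it multiplies $G$ by $\pm1$. The function $G^2$ now contradicts Theorem 1.1. ∎

**Lemma 3.2.** *Let $y\ne y'$ be points of $\ell\cap\Gamma$.*

*1) If $\xi\in L$, $\xi'\in L'$ and $\xi\xi'$ is a square in $K$, then $\xi$ and $\xi'$ have empty supports.*

*2) If $\operatorname{supp}\Delta\neq\emptyset$, then $\Delta_y\Delta_{y'}$ is not a square in $L(y,y')$.*

*3) $D_yD_{y'}$ is not a square in $U$.*

*4) If $n=3$ and $\operatorname{supp}\Delta=\operatorname{supp}D$, then $\prod_{y\in\ell\cap\Gamma}\Delta_y\in L$ has non-empty support.*

**Proof.** 1) Apply Lemma 3.1 to the families where $\xi$ has odd order.

2) By double transitivity, any two distinct families with the same $\pi(e)$ are induced, through $y$ and $y'$, by one valuation of $L(y,y')$. This valuation is unramified over $L$. If $\Delta_y\Delta_{y'}$ were a square, the condition $\pi'(e)\in\operatorname{supp}\Delta$ would depend only on $\pi(e)$, contrary to Lemma 3.1.

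3) The group of $U/L(y,y')$ is $S_{n-2}$. So if the statement fails, $D_yD_{y'}$ or $DD_yD_{y'}$ is a square in $L(y,y')$. Put $\mathcal X=\operatorname{supp}D$. As in 2), over a curve outside $\mathcal X$ either all families satisfy $\pi'(e)\in\mathcal X$ or none does. Let $\mathcal Y$ be the finite set of curves of the first kind. Then
$$\pi'(e)\in\mathcal X\ \Rightarrow\ \pi(e)\in\mathcal X\cup\mathcal Y,\qquad \pi(e)\in\mathcal Y\ \Rightarrow\ \pi'(e)\in\mathcal X.$$
The same holds with $\pi,\pi'$ interchanged. Thus $\pi(e)\in\mathcal X\cup\mathcal Y$ if and only if $\pi'(e)\in\mathcal X\cup\mathcal Y$, contrary to Lemma 3.1.

4) An irreducible cubic has a smooth inflection point. In a suitable affine chart, $\Gamma$ is given near this point by $(t,t^3+O(t^4))$. Let $s(t)$ be the slope of the tangent, $q(t)$ the value of $Q$ on the tangent, and $\mu$ the order of $q$ at $0$.

On the line of slope $s(t)+\epsilon$ through the point $t$, we have $Q=q+\epsilon q'/s'+O(\epsilon^2)$. Hence the reflection is given by $1/\epsilon+1/\epsilon'=-q'/(s'q)$. For $\epsilon\sim ct^2$ and $\epsilon'\sim c't^2$ this becomes
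$$\frac1c+\frac1{c'}=-\frac{\mu}{6}.\tag{3.1}$$

Near the inflectional tangent, the lines of $\operatorname{supp}D$ are the tangents at points near the inflection. Those through the point $t$ touch $\Gamma$ at $t$ or at $-t/2+o(t)$, so they have $c=0$ or $c=-9/4$.

Reflect the second one. We get a line $\ell(t)$ with slope $\sim ut^2$, where $u=3+18/(8-3\mu)\ne0$. Its two other intersection points are $\sim\rho t$, where $\rho^2+\rho+1=u$. The discriminant of this equation is $9(16-3\mu)/(8-3\mu)$. It is not a rational square, because $(16-3\mu)(8-3\mu)\equiv2\pmod 3$.

So $\rho\notin\mathbb Q$, and at these two points $c=u/\rho^2-3\notin\mathbb Q$. By (3.1), the lines reflected there have finite $c'\notin\mathbb Q$, and so they are not in $\operatorname{supp}D$. Exactly one factor $\Delta_y$ therefore has odd order along the curve traced by $\ell(t)$. ∎

## 4. Confocal conics.

Let $D_C=0$ be the dual of a conic $C$. The points of $\ell\cap C$ generate $L(\sqrt{D_C})$. For the conics of one confocal family we can write $D_C=(f-f_C)Q$, where $f$ is a rational function and the $f_C$ are constants. On the pencil through a point of $C$, the function $f$ has degree two and its involution is the reflection. Thus the reflections preserve $f$.

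Parametrize $C$ by $x\in\mathbb{CP}^1$. The value of $Q$ on the tangent at $x$ is a quartic $q(x)$, whose roots correspond to the base points of the pencil of dual conics. Since $Q=0$ is a pair of distinct lines, the multiplicities are $(1,1,1,1)$, $(2,1,1)$, $(2,2)$ or $(3,1)$. Type $(2,2)$ consists of circles. We call the conics of type $(3,1)$ *isotropic parabolas*.

Let us recall why move III is valid. Let $\mathbf k$ be the algebraic closure of $\mathbb C(f)$, and orient lines by a choice of $\sqrt Q$. The oriented lines with a given generic value of $f$ form a curve over $\mathbf k$. For circles we take the component with a given angular momentum. The invariant area form divided by $df$ has the form $dx/\sqrt{\text{quartic}}$ on this curve. It is the invariant differential of an elliptic curve, of the multiplicative group or of the additive group.

Since $D_C=(f-f_C)Q$, each of the two reflections in $C$ is a birational map of this curve over $\mathbf k$. It preserves the differential, so it is a translation. Translations commute.

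Now let a conic block $B$ take $\ell$ to $\ell'$, and let $K$ be generated over $L$ by its vertices. The ratios $D_{C_i}/D_{C_j}$ are functions of $f$, and therefore
$$K=L\big(\sqrt{D_{C_1}},\dots,\sqrt{D_{C_r}}\big).$$
The same formula holds over $L'$. Both Galois groups are $(\mathbb Z/2)^r$. The *discriminants of $B$* are the non-empty products of distinct $D_{C_i}$.

We need explicit formulas for isotropic parabolas. Take isotropic coordinates $X,Y$ and write lines as $Y=wX+\alpha$, so that $Q=w$. Up to interchanging $X$ and $Y$, the tangents to an isotropic parabola are given by
$$\alpha=\beta w^2+\beta_1w+\beta_2,\quad \beta\ne0,\qquad\text{and}\qquad f=w+\frac{\beta_2-\alpha}{\beta w}.\tag{4.1}$$
Only $\beta_1$ varies in the confocal family, so $\beta=\beta(B)$ depends only on the block.

The slope $s$ of $C$ at a point of $\ell\cap C$ satisfies $(s-w)^2=w(f-f_C)$, and the reflection law is $ww'=s^2$. Hence, with $w=z^2$ and suitable signs of the roots, the block acts by
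$$z\mapsto z+\sigma,\qquad \sigma=\sigma_1+\dots+\sigma_r,\quad \sigma_i=n_i\sqrt{f-f_{C_i}}.\tag{4.2}$$

Let $\widetilde C$ be a conic outside this family. With $h=(\alpha-\beta_2)/\beta=w(w-f)$, write
$$D_{\widetilde C}=c_0+c_1w+c_2w^2+c_3h+c_4wh+c_5h^2.$$
Only $c_1$ varies in the confocal family of $\widetilde C$. Regard $D_{\widetilde C}$ as a polynomial in $z$ over $\mathbf k$. Its nonzero roots are simple and are not shared by other conics. Fix an expansion of $\mathbf k$ into Puiseux series at $f=\infty$, and call $\lim z/\sqrt f$ the *rate* of a root. There are two cases.

**(a)** $(c_4,c_5)\ne(0,0)$. Substitute $w=Rf$. The roots $R$ tend to those of $R^2(R-1)$ or $R^2(R-1)^2$, so all rates are $0$ or $\pm1$. Some nonzero root has rate $0$, since otherwise $c_0=c_1=c_3=0$ and the conic is singular.

**(b)** $c_4=c_5=0$. Then $\widetilde C$ has the form (4.1) with a coefficient $\tilde\beta$, and its equation is
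$$f=Aw+A_0+A_1/w,\qquad A=1-\tilde\beta/\beta\neq1 .$$
If $A=0$, then $A_1\neq0$, and the roots are nonzero and have rate $0$. If $A\ne0$, the roots are
$$z=\frac\kappa2\Big(\pm\sqrt{f-\mu_1}\pm\sqrt{f-\mu_2}\Big),\qquad \kappa^2=\frac1A,\quad \mu_{1,2}=A_0\pm2\sqrt{AA_1}.\tag{4.3}$$

Call a curve in the dual plane *transversal* if $f$ is not constant on it.

**Lemma 4.1.** *Let $B$ be a conic block. Let the support of $\Delta\in L'$ contain a transversal curve, and let $N$ be the norm of $\Delta$ from $K$ to $L$. Then*

*1) The support of $N$ contains a transversal curve.*

*2) Suppose that $N$ is, modulo squares, a discriminant of a conic block $\widetilde B$ from another confocal family. Then both blocks have the form (4.1) in the same coordinates, and*
$$0<\beta(\widetilde B)/\beta(B)<1.$$

**Proof.** The norm is a composition of $r$ quadratic norms, one for each conic. So it suffices to consider $n$ reflections in one conic $C$.

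Extend them to a billiard sequence $x_j$, $j\in\mathbb Z$, with $\ell=x_0x_1$ and $\ell'=x_nx_{n+1}$. Then $K=\mathbb C(x_0,x_1)$, the shift $x_j\mapsto x_{j+1}$ is an automorphism of $K$ over $\mathbb C(f)$, and
$$N(x_0x_1)=\Delta(x_nx_{n+1})\,\Delta(x_{-n}x_{1-n}).\tag{4.4}$$

Let $v$ be a place of $K$ over $\mathbb C(f)$. Its residue field is the function field of a complex curve. Let $\bar x_j$ be the residue of $x_j$, and let $d_j$ be its degree on that curve. The chord $\bar x_j\bar x_{j+1}$ either traces a transversal curve or stays at a base point of the pencil. In the first case $v$ is unramified over the field of this chord. At a simple base point it is ramified, so functions of the chord have even order.

If some $\bar x_j$ is a multiple root of $q$, then all $\bar x_j$ equal this root. Indeed, the pencil through this point is tangent to all smooth dual conics of the family. We choose $v$ so that one chord traces a transversal curve of $\operatorname{supp}\Delta$. Then no $\bar x_j$ is a multiple root.

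We claim that the sequence $\bar x_j$ is not periodic. The points $x_{j\pm1}$ are the roots of a quadratic form whose coefficients have degree one in $f$ and two in $x_j$.

In type $(1,1,1,1)$ these coefficients have no common zero, since a component of a singular member of the pencil joins two base points and cannot be tangent to $C^*$. Hence
$$d_{j-1}+d_{j+1}=2d_j+\deg f>2d_j,\tag{4.5}$$
and the claim follows.

In types $(2,1,1)$ and $(2,2)$ we may take $q=x^2+\varepsilon$, with $\varepsilon=1$ and $\varepsilon=0$ respectively. The pencil is $(x-y)^2=(\lambda-2)(xy+\varepsilon)$, where $\lambda$ is a Möbius function of $f$. Thus
$$x_{j-1}+x_{j+1}=\lambda x_j,\qquad x_{j-1}x_{j+1}=x_j^2+\varepsilon(2-\lambda).\tag{4.6}$$
The $\bar x_j$ are finite and not all zero, so periodicity would make $\lambda$ constant. In type $(3,1)$ the claim follows from (4.2).

A shift fixing $v$ would act on the residue field with finite order. Hence the shifts of $v$ are distinct. The set $J$ of indices $j$ for which $\Delta(x_jx_{j+1})$ has odd order at $v$ is therefore finite and non-empty.

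By (4.4), the corresponding set for $N$ is the symmetric difference of $J-n$ and $J+n$. It contains two indices which differ by a nonzero multiple of $2n$. After renumbering they are $0$ and $p\ge2$. The chords $\bar x_0\bar x_1$ and $\bar x_p\bar x_{p+1}$ trace transversal curves of $\operatorname{supp}N$. This proves 1).

In 2) these curves are smooth conics. The preimage of a smooth conic in $C\times C$ is a symmetric irreducible curve of bidegree $(2,2)$ or a pair of curves of bidegree $(1,1)$. Hence $d_0=d_1$ and $d_p=d_{p+1}$, and these numbers are $1$ or $2$. By (4.5), type $(1,1,1,1)$ is impossible.

In the next two types the sequence $d_j$ is convex. For $\varepsilon=0$ this follows from the second equation in (4.6). For $\varepsilon=1$, let $\nu,\nu'\ge0$ be the pole orders of $\bar x_j$ and $\lambda$ at a point. The pole orders of $\bar x_{j\pm1}$ add up to the larger pole order of the two right-hand sides of (4.6). This equals $2\nu$ if $\nu\ge\nu'$, and exceeds $2\nu$ otherwise.

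Consequently $d_0=\dots=d_{p+1}$. If the common value were $2$, then $v$ would be fixed by $x_j\mapsto x_{1-j}$ and by $x_j\mapsto x_{2p+1-j}$, and hence by a shift. So the common value is $1$. For $\varepsilon=0$, the non-constant function $\bar x_3/\bar x_0=(\bar x_1/\bar x_0)^3$ then has degree at most two. For $\varepsilon=1$, each pole of $\lambda$ is a pole of $\bar x_1$, so $\bar x_0+\bar x_2$ has a multiple pole. Both conclusions are impossible.

Type $(3,1)$ remains. Here $N(z)=\Delta(z+\sigma)\Delta(z-\sigma)$, so each coset of $2\sigma\mathbb Z$ in $\mathbf k$ contains an even number of points where $N$ has odd order. Thus every nonzero root of the discriminant is accompanied by another one, and their rates differ by a nonzero even integer. This excludes case (a), and case (b) with $A=0$. In (4.3) the rates belong to $\{0,\pm\kappa\}$, so $\kappa$ is an integer. Since $A\neq1$, we get $0<A<1$. ∎

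## 5. Conjugacy of the branches.

Let a reduced trajectory consist of blocks $B_1,\dots,B_m$. Renumber the lines so that $B_i$ takes $\ell_{i-1}$ to $\ell_i$. Let $L_i=\mathbb C(\ell_i)$, let $K_i$ be the field of $B_i$, and put
$$F_{ab}=K_aK_{a+1}\cdots K_b.$$
For $0<j<m$, let $U_j$ and $V_j$ be the Galois closures of $K_{j+1}$ and $K_j$ over $L_j$. Put
$$G_j^+=\operatorname{Gal}(K_jU_j/K_j),\qquad G_j^-=\operatorname{Gal}(K_{j+1}V_j/K_{j+1}).$$

We will use the fact that every nontrivial quotient of $S_n$ or $(\mathbb Z/2)^r$ maps onto $\mathbb Z/2$. Hence two Galois extensions with such groups are linearly disjoint unless they share a quadratic subextension.

Call $j$ a *repetition* if $B_j$ and $B_{j+1}$ are reflections in the same mirror of degree $n\ge3$. Then $U_j=V_j$ and $G_j^\pm=S_{n-1}$. Otherwise the discriminants of the two blocks have different supports, so $U_j$ and $V_j$ are linearly disjoint, and $G_j^\pm$ are their full groups over $L_j$. In both cases the quadratic subextensions of $K_jU_j/K_j$ are given by the discriminants of $B_{j+1}$.

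The group $G_j^+$ is a 2-group if $B_{j+1}$ is a conic block or $j$ is a repetition of a cubic. In all other cases $G_j^+=S_s$ with $s\ge3$, and $K_jK_{j+1}/K_j$ has no intermediate fields.

Lemmas 3.2, 1) and 4.1, 1) give the following fact:

$(*)$ *If $\Delta\in L_b$ is a discriminant of $B_{b+1}$ and $\xi\in L_{b-1}$, then $\xi\Delta$ is not a square in $K_b$.*

**Proposition 5.1.** *Let $0<a<b<m$. Then*

*1) The Galois group of $V_aF_{a+1,b}U_b$ over $F_{a+1,b}$ is $G_a^-\times G_b^+$.*

*2) Let $b\ge a+2$, and let $\Delta\in L_b$ be a discriminant of $B_{b+1}$. Let $\xi\in K_a$; if $a$ is a repetition of a cubic, allow $\xi\in K_aK_{a+1}$. Then $\xi\Delta$ is not a square in $F_{ab}$.*

**Proof.** We use induction on $b-a$, for the trajectory and its reverse at the same time.

By definition if $b=a+1$, and by induction otherwise, $V_a$ and $U_b$ separately have groups $G_a^-$ and $G_b^+$ over $F_{a+1,b}$. If 1) fails, the product of a discriminant of $B_a$ and a discriminant of $B_{b+1}$ is a square in $F_{a+1,b}$. This contradicts $(*)$ or 2). So it remains to prove 2).

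Let $a\le j<b$. By induction, $F_{aj}U_j/F_{aj}$ has group $G_j^+$. We first derive three further consequences of the induction hypothesis.

**(i)** *Let $G_j^+=S_s$, $s\ge3$, and let $y,y'$ be two of the points it permutes. Let $L_j\subset E\subset K_j$, with $E=K_j$ if $j$ is a repetition. Suppose that $\eta\in EK_{j+1}$ becomes a square in $F_{a,j+1}$ after multiplication by an element of $F_{aj}$. Then the product $\theta=\eta_y\eta_{y'}$ of the corresponding conjugates is a square in $E(y,y')$.*

Clearly $\theta$ is a square in $F_{aj}(y,y')$. Let $F'\supset F$ be neighbors in the tower $F_{aj}\supset F_{a+1,j}\supset\dots\supset K_j\supset E$. Every quadratic subextension of $F'U_j/FU_j$ is generated by $\sqrt\delta$ with $\delta\in F$. This follows from 1), and at the last step from the disjointness of $U_j$ and $V_j$.

So if $\theta$ is a square in $F'U_j$, then $\theta\delta$ is a square in $FU_j$ for some $\delta\in F$. Multiply its three conjugates under a cycle $(y\,y'\,y'')$. We find that $\delta$, and hence $\theta$, is a square in $FU_j$. Going down the tower gives $\sqrt\theta\in EU_j\cap F_{aj}(y,y')=E(y,y')$.

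**(ii)** *Let $a<j$, let $G_j^+$ be a 2-group, and let $\theta\in U_j$ be a square in $F_{a,j+1}$. Then $\theta\delta$ is a square in $K_jK_{j+1}$, where $\delta\in L_{j-1}$ is $1$ or a discriminant of $B_{j-1}$, and $\sqrt\delta\in K_{j-1}K_j$. If moreover $\theta\in K_j$ is a square in $F_{aj}$, then $\theta\delta$ is a square in $K_j$.*

Let $a\le i\le j-2$, and suppose that $\theta$ is a square in $F_{i,j+1}$ but not in $F_{i+1,j+1}$. By 1), its product with a discriminant of $B_i$ is a square in $F_{i+1,j+1}$. This contradicts 2) for the pair $(i,j)$ of the reversed trajectory. Thus $\theta$ is a square in $F_{j-1,j+1}$, and 1) for $(j-1,j)$ provides $\delta$. The last assertion follows from $F_{aj}\cap K_jU_j=K_j$.

**(iii)** *Let $B_{j+1}$ be a conic block. Suppose that $\eta\in K_{j+1}$ becomes a square in $F_{a,j+1}$ after multiplication by an element of $F_{aj}$. Then its norm $N\in L_j$ is a square in $K_j$. Thus either $N$ is a square in $L_j$, or $B_j$ is a conic block and $N$ is one of its discriminants modulo squares.*

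The degree of $K_{j+1}/L_j$ is even, so $N$ is a square in $F_{aj}$. If $a<j$, apply (ii), and note that $\delta=1$ by $(*)$ for the reversed trajectory.

Now put $j=b-1$ and assume that $\xi\Delta=c^2$ with $c\in F_{ab}$. Note that $\xi\in F_{aj}$.

When $G_j^+$ has order two, we denote conjugation by a prime and put $\theta=\Delta\Delta'$ and $\sqrt\theta=cc'/\xi\in F_{aj}$. We will then use the element
$$\eta=\Delta+\Delta'+2\sqrt\theta,\qquad \xi\eta=(c+c')^2,\qquad \eta\Delta=(\Delta+\sqrt\theta)^2.\tag{5.1}$$
It is nonzero. Indeed, $\eta=0$ would give $\Delta=\Delta'$, contrary to Lemma 3.2, 2) or Lemma 4.1, 1).

In Cases 1–3 below, $B_b$ is a reflection in a mirror $\Gamma$ of degree $n\geq3$ at a point $y\in\ell_j$, so that $\Delta=\Delta_y$. If $j$ is a repetition, $x\in\ell_j$ denotes the vertex of $B_j$.

**Case 1: $j$ is not a repetition, or $n\ge5$.** By (i), $\Delta_y\Delta_{y'}$ is a square in $L_j(y,y')$ or, for a repetition, in $L_j(x,y,y')$. For $n\ge5$, the second field contains no quadratic extension of the first. This contradicts Lemma 3.2, 2).

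**Case 2: $j$ is a repetition and $n=4$.** By (i), the product of any two of the four conjugates of $\Delta$ is a square in $U_j$. So the product $N\in L_j$ of all four equals $1$ or $D$ modulo squares. Taking the norm of $\xi\Delta$ to $F_{aj}$, we see that $\xi N\Delta_x$ is a square in $F_{aj}$.

If $N$ is a square, then $\Delta_x\Delta_y$ is a square in $F_{ab}\cap U_j=L_j(x,y)$, contrary to Lemma 3.2, 2).

Otherwise $\xi\Delta_x\,D(\ell_j)$ is a square in $F_{aj}$. Here $\Delta_x\in L_{j-1}$, so $\xi\Delta_x\in F_{a,j-1}$. Apply (i) at the index $j-1$ to $D(\ell_j)\in K_j$. The result contradicts Lemma 3.2, 3).

**Case 3: $j$ is a repetition and $n=3$.** By (ii), $\theta\delta$ is a square in $K_j$. So is $N\cdot\Delta_x\delta$, where $N=\Delta_x\theta\in L_j$ and $\Delta_x\delta\in L_{j-1}$. Lemma 3.2, 1) gives
$$\operatorname{supp}N=\emptyset,\qquad \operatorname{supp}\delta=\operatorname{supp}\Delta .$$
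In particular $\delta\neq1$. Since $\sqrt\delta\in K_{j-1}K_j$, either $j-1$ is a repetition or $B_{j-1}$ is a conic block. The first option contradicts Lemma 3.2, 4).

Thus $E=L_{j-1}(\sqrt\delta)\subset K_{j-1}$, the element $\eta$ of (5.1) lies in $EK_j$, and $\xi\in F_{a,j-1}$. Regard $K_j$ as the field of pairs $(x,\ell_j)$, so that $\ell_j$ traces $\pi(e)$ and $\ell_{j-1}$ traces $\pi'(e)$. Let $S$ consist of the families $e$ for which $\pi'(e)\in\operatorname{supp}\Delta$, or $\eta$ has odd order at some valuation of $EK_j$ over $e$. This set is finite and non-empty.

By (i) at the index $j-1$, the element $\eta_x\eta_{x'}$ is a square in $E(x,x')$ for distinct $x,x'\in\ell_{j-1}\cap\Gamma$. Also, $E/L_{j-1}$ is unramified along $\pi'(e)$ when this curve is outside $\operatorname{supp}\Delta$. As in Lemma 3.2, 2), the condition $e\in S$ depends only on $\pi'(e)$.

Next, suppose that two distinct families lie over one curve $\pi(e)$. The inertia group fixes two of the three points, so $U_j/L_j$ is unramified there. Since $N$ has even order, either none or two of $\Delta_x,\Delta_y,\Delta_{y'}$ have odd order. In the first case, the last identity in (5.1) shows that neither family is in $S$. In the second case both are in $S$: either $\Delta_x$ has odd order, or $\delta$ has even order while $\Delta_y$, and hence $\eta$, has odd order.

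So the condition $e\in S$ also depends only on $\pi(e)$. This contradicts Lemma 3.1.

**Case 4: $B_b$ is a conic block.** Let $N\in L_j$ be the norm of $\Delta$. By (iii) and Lemma 4.1, $N$ is a discriminant of $B_j$ modulo squares, both blocks consist of isotropic parabolas, and
$$0<\beta(B_j)/\beta(B_b)<1.\tag{5.2}$$
We exclude this configuration in three steps.

*Step 1. The block $B_b$ has only one conic.* Let $g\ne1$ be in $G_j^+$. By (ii), $\Delta\cdot g\Delta\cdot\delta$ is a square in $K_jK_b$. If $\delta\ne1$, its norm from $K_j$ to $L_j$ is a square in $K_b$. Lemma 4.1 for the reversed block $B_j$ then gives $0<\beta(B_b)/\beta(B_j)<1$, contrary to (5.2).

Hence $\Delta\cdot g\Delta$ is a square in $K_jK_b$, and so it is an element of $L_j$ times a square in $K_b$. If $|G_j^+|>2$, multiply its conjugates under a complement of $\{1,g\}$. This shows that $N$ is a square in $K_b$, contrary to Lemma 4.1, 1).

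Denote the conic of $B_b$ by $C$. Now (5.1) applies with $\theta=N$, and $\eta\in K_j$. Changing the sign of $\sqrt N$ multiplies $\eta$, modulo squares, by $(\Delta-\Delta')^2$, that is, by $D_C$. By (iii) at the index $j-1$, the norm $N'\in L_{j-1}$ of $\eta$ is, modulo squares, $1$ or a discriminant of a conic block $B_{j-1}$.

*Step 2. The roots of $N'$.* Use $f,\sigma,r$ from (4.2) for the block $B_j$. Let $z$ be the coordinate of $\ell_j$, and $t=z-\sigma$ that of $\ell_{j-1}$. Then
$$N'(t)=\prod_g\eta^g(t+g\sigma),\tag{5.3}$$
where $g$ runs over the sign changes of $\sigma_1,\dots,\sigma_r$ and acts on the coefficients of $\eta(z)$. Number the conics so that the sign change $g_1$ of $\sigma_1$ alone changes the sign of $\sqrt N$. Then $\eta^g\eta^{gg_1}$ equals $D_C$ modulo squares.

The roots of $D_C$ are given by (4.3), and by (5.2) the number $\kappa$ is purely imaginary. Write a nonzero root as $\kappa\omega$, where $\omega$ is a half-sum of two square roots. We will compare coefficients with respect to the functions $\sqrt{f-\mu}$, $\mu\in\mathbb C$, which are linearly independent over $\mathbb C$.

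Fix $g$, and add the orders of (5.3) over the coset $\kappa\omega-g\sigma+2\sigma_1\mathbb Z$. The pair of factors $g,gg_1$ contributes an odd number. Every other such pair contributes an even number, because distinct roots of $D_C$ differ by combinations with purely imaginary coefficients. Hence this coset contains a root of a conic of $B_{j-1}$.

For a suitable expansion at infinity, the rate of this root is not real. So the roots of the conics of $B_{j-1}$ also have the form (4.3), with a common non-real constant $\pm\kappa'$. Compare imaginary parts, using that the absolute values of the coefficients of a nonzero half-sum add up to one. We find that the sign can be chosen so that $\operatorname{Im}\kappa'=\operatorname{Im}\kappa$, and that the root is then $\kappa'\omega$. Therefore
$$(\kappa-\kappa')\,\omega\in g\sigma+2\sigma_1\mathbb Z\qquad\text{for all } g.$$
It follows that $r=1$ and that $\omega$ is proportional to $\sigma$. Thus $\mu_1=\mu_2$ in (4.3), that is, $A_1=0$ for $C$.

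Both $N'$ and $D_C$ have even order at all points of $\sigma\mathbb Z$. By (5.3), the parity of the order of $\eta$ is periodic on $\sigma\mathbb Z$. Since $\eta$ has finitely many zeros and poles, it has even order at $z=0$.

*Step 3. The order of $\Delta$ at $z=0$.* Let $\hat f,\hat\sigma$ correspond to $B_b$. The condition $A_1=0$ says that the two parabolas have the same $\beta_2$, so it is symmetric. Hence $N=\Delta(z+\hat\sigma)\Delta(z-\hat\sigma)$ has odd order at exactly two finite points, which are opposite.

The points where the function $\Delta(\cdot)$ has odd order therefore form a progression with step $2\hat\sigma$, symmetric about $0$. This function is even, so the progression does not contain $0$. Thus it contains $\pm\hat\sigma$, and the element $\Delta=\Delta(z+\hat\sigma)$ has odd order at $z=0$.

Since $A_1=0$, the function $\hat f$ is an affine function of $f-Az^2$. So the orders at $z=0$ in Steps 2 and 3 come from the same valuation of $\mathbb C(f,z)=\mathbb C(\hat f,z)$. Adjoining $\sigma$ and $\hat\sigma$, which are square roots of units, does not ramify it. Thus $\eta\Delta$ has odd order, contrary to (5.1). ∎

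**Proof of Theorem 2.2.** By Proposition 5.1, the group of $F_{1j}U_j/F_{1j}$ is $G_j^+$ for every $j$. It acts transitively on the choices, without returns, of the block $B_{j+1}$. The choices of $B_1$ are conjugate over $L_0$. This proves 1).

Suppose that $\ell_m$ is rational in $\ell_0$. By 1), all choices of $B_m$ give the same last line. For a conic block this means $L_m\subset L_{m-1}$. Then the norm of every element of $L_m$ is a square, contrary to Lemma 4.1, 1).

For a mirror of higher degree, the lines reflected at two distinct points of $\ell_{m-1}$ coincide, and so they equal $\ell_{m-1}$. But a generic line is neither tangent nor normal to the mirror. ∎

## 6. Invisible trajectories of the exterior problem.

Consider a bounded body in $\mathbb R^2$ whose boundary consists of finitely many algebraic arcs. A ray is *invisible* if, after finitely many transversal reflections (at least one), it leaves along the oriented line on which it arrived. Plakhov conjectured that such rays have measure zero for all piecewise smooth bodies [12, Conjecture 8.2]. For algebraic arcs avoiding the isotropic points, odd numbers of reflections were excluded in [4]. The classification removes both restrictions.

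**Theorem 6.1.** *For every piecewise algebraic planar body, the invisible rays have measure zero.*

**Proof.** Otherwise, by analyticity, an open set of rays is invisible, and its complexification is a closed trajectory. Let $v_i$ be the unit direction after the $i$-th reflection, and put
$$T=\sum_{i=1}^k x_i\cdot(v_{i-1}-v_i).$$
On the real rays, $T=\sum_{i<k}|x_{i+1}-x_i|-(x_k-x_1)\cdot v_0>0$.

Move I preserves $T$. A string of flat mirrors with product $g$ and final direction $v$ contributes $-g(0)\cdot v$ to $T$. It follows by substitution that move II preserves $T$.

For move III, the reflection law gives $dT=p\cdot dv_0-p'\cdot dv_k$, where $p,p'$ are any points of the first and last lines. So this move changes $T$ by a constant. Let $K$ be the field of the two reflections involved. All the directions are vectors over $K$ divided by $\sqrt Q$, and $\sqrt Q\notin K$. Hence the constant is zero.

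By Theorem 2.1, the moves lead to a string of flat mirrors whose product is the identity. Thus $T=0$, a contradiction. ∎
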